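\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\nn}{\mathsf n}
\newcommand{\nb}{\bar{\mathsf n}}
\newcommand{\at}{\mathsf a}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}

\title{\sc Escape of mass and Strichartz inequalities on hyperbolic manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on a hyperbolic manifold of finite volume, in any dimension, a fixed proportion of the mass of every cusp form stays in a fixed compact set. The proportion depends only on the dimension, and no arithmetic assumption is made. This follows from an observability inequality for logarithmic quasimodes, in which the zero angular modes are the only obstruction. As an application, we find the optimal loss in the Schr\"odinger-Strichartz inequalities in the cusps of infinite area hyperbolic surfaces of finite type. Away from the zero modes it is $1/(2p)$, up to an arbitrarily small amount.
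\end{abstract}

\section{Introduction}

Strichartz inequalities measure how solutions to dispersive equations spread out. Consider the Schr\"odinger equation on a surface and an admissible pair of exponents,
\begin{equation}\label{adm}
\frac1p+\frac1q=\frac12,\qquad 2<q<\infty .
\end{equation}
On a closed surface, Burq, G\'erard and Tzvetkov \cite{BGT} proved that, for $\varphi\in C_0^\infty(\R)$ and $h\in(0,1]$,
\begin{equation}\label{semi}
\|e^{it\Delta}\varphi(-h^2\Delta)u_0\|_{L^p([0,h];L^q)}\le Ch^{-\sigma}\|u_0\|_{L^2}
\end{equation}
with $\sigma=0$. Bouclet \cite{Bou} examined what remains of this in a cusp, where the injectivity radius tends to zero. No estimate survives for the zero angular mode. The other modes satisfy (\ref{semi}) with $\sigma=\sigma_{\rm S}:=1/(2p)$, and this exponent is sharp. Adding up $1/h$ such estimates gives a loss of $3/(2p)$ derivatives on $[0,1]$, whose optimality is left open in \cite{Bou}.

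The loss is caused by waves of frequency $\lambda=1/h$ with small nonzero angular momentum. They travel a distance $\log\lambda$ up the cusp and fall back. Their behaviour over longer times depends on whether they can go up again and again. On a surface of revolution they can, because angular momentum is conserved. On a hyperbolic manifold, the stationary form of this question is the problem of \emph{escape of mass}: can a sequence of normalized eigenfunctions tend to zero in $L^2_{\rm loc}$?

For Hecke eigenfunctions on the modular surface, Soundararajan \cite{Sou} showed that no mass escapes, which completed Lindenstrauss's proof of quantum unique ergodicity \cite{Lin}. For arbitrary surfaces of finite area, complete escape was ruled out very recently by Cohen, Li and Tao \cite{CLT}; see also the related uncertainty principle of Cohen and Dyatlov \cite{CD}. The results we know of in higher dimension, such as \cite{dFS} in dimension four, require Hecke operators. The general problem is a borderline one in every dimension. The uncertainty principle forces quantum limits on compact quotients to have at least half of the maximal entropy \cite{AN}, and exactly half of the maximal entropy can escape into a cusp \cite{ELMV,EKP}.

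In this paper we rule out complete escape of mass in all dimensions, with constants that do not depend on the manifold. We then return to Strichartz inequalities on surfaces.

Let us fix the setting. Let $n\ge1$, let $\Gamma$ be a discrete group of orientation preserving isometries of $\Hy^{n+1}=\{(x,y):x\in\R^n,\ y>0\}$, and set $\M=\Gamma\backslash\Hy^{n+1}$. Torsion is allowed. A \emph{system of cusps} is a $\Gamma$-invariant family $\mathcal B$ of disjoint open horoballs with the following property. In coordinates where a given $B\in\mathcal B$ is $\{y>1\}$, the group $\Gamma$ contains a lattice $\Lambda$ of translations of $\R^n$ with covering radius at most $1$. The \emph{height} $\eta$ is the distance to the complement of the horoballs. Thus $\eta=\log y$ in $B$, and $\eta=0$ outside the cusps. If $\M$ has finite volume, sufficiently small neighbourhoods of all its cusps form such a system, and the sets $\{\eta\le R\}$ are compact. In the cusps, $\Pi u$ denotes the average of $u$ over $\R^n/\Lambda$, that is, its zero angular mode. We set $\Pi^c=1-\Pi$. Unlabelled norms are $L^2$ norms.

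\begin{theo}[Observability from outside the cusps]\label{main}
There are constants $C,R_0,\lambda_0$, depending only on $n$, such that for all $\Gamma$ and $\mathcal B$ as above, all $\lambda\ge\lambda_0$ and all $u\in{\rm Dom}(\Delta)$,
\[
\|u\|\le C\Big(\|u\|_{L^2(\eta\le R_0)}+\|\Pi u\|_{L^2(\eta\ge\log\lambda)}+\frac{\log\lambda}{\lambda}\|(\Delta+\lambda^2)u\|\Big).
\]
\end{theo}

The second term cannot be dropped, and the factor $\log\lambda/\lambda$ is optimal. To see this, test the inequality on $y^{n/2+i\lambda}\chi(\eta/L)$ with $\chi\in C_0^\infty(1,2)$. Let $L\to\infty$ for the first claim, and take $L=\frac13\log\lambda$ for the second. The form of the inequality is modelled on the estimate of Dyatlov and Jin \cite{DJ} for compact surfaces.

A cusp form is an $L^2$ eigenfunction with $\Pi u=0$. Every $L^2$ eigenfunction with eigenvalue at least $n^2/4$ is one.

\begin{coro}[No complete escape of mass]\label{cor}
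There are $c,R>0$, depending only on $n$, such that every cusp form $u$ on every hyperbolic manifold or orbifold $\M$ of finite volume and dimension $n+1$ satisfies
\[
\int_{\eta\le R}|u|^2\ge c\int_\M|u|^2 .
\]
In particular, every quantum limit on $\M$ has total mass at least $c$.
\end{coro}

For $n=1$ the absence of complete escape is due to \cite{CLT}. To our knowledge it is new for every $n\ge2$. We do not prove that no mass at all escapes, and $c$ is not explicit.

Our second theorem concerns surfaces on which waves can leave through a funnel.

\begin{theo}[Optimal Strichartz estimates away from zero angular modes]\label{str}
Let $\mathcal S$ be a complete orientable hyperbolic surface of finite topological type and infinite area, which is non-elementary and has a cusp. Let $(p,q)$ satisfy (\ref{adm}), let $\mathcal K\subset\mathcal S$ be compact and let $\eps>0$. Then
\begin{align*}
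\|e^{it\Delta}u_0\|_{L^p([0,1];L^q(\mathcal K))}&\le C\|u_0\|_{H^\eps},\\
\|\Pi^ce^{it\Delta}u_0\|_{L^p([0,1];L^q(\eta>0))}&\le C\|u_0\|_{H^{\sigma_{\rm S}+\eps}} .
\end{align*}
The second estimate fails if $\sigma_{\rm S}+\eps$ is replaced by any $\sigma<\sigma_{\rm S}$.
\end{theo}

On these surfaces, passing from $[0,h]$ to $[0,1]$ therefore costs no power of $h$. Without cusps, such estimates were proved in \cite{BGH} under a pressure condition, and in general in \cite{Wan,HSTZ}, following the spectral gap theorem of Bourgain and Dyatlov \cite{BD}. The pressure condition never holds when there is a cusp. We do not determine the optimal loss on surfaces of finite area.

Let us describe the proof of Theorem \ref{main}. Set $T\approx\log\lambda$. Near each point of the frame bundle, a quasimode is modelled by a function on $\R^n$. This function governs the geodesics at one time, and its Fourier transform governs them at a time $T$ earlier. Geodesics that stay mostly in the cusps define sets $X,Y\subset\R^n$ with $|X||Y|\approx1$, so volume alone gives no contradiction. Both sets look locally like lattices, and Poisson summation would allow them to be dual to each other. They are, however, images of lattices under inversions. The curvature of the inversion makes $X\cap(z-X)$ much smaller than $X$, and this is enough.

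Several ingredients are borrowed. The lifts are those of Zelditch and Wolpert \cite{Zel,Wol}; see also \cite{SV}. Additive structure was brought into uncertainty principles by Dyatlov and Zahl \cite{DZ}. The comparison of two times at logarithmic distance goes back to Faure and Nonnenmacher \cite{FN}. Coding geodesics by their cusp excursions is the method of \cite{ELMV}, and is also used in \cite{CLT}.

The paper is organized as follows. Section \ref{s2} contains the uncertainty principle and Section \ref{s3} the estimates on excursions. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s4}, and Theorem \ref{str} in Section \ref{s5}.

\section{Microlocal lifts and uncertainty principle}\label{s2}

\subsection{Lifts}

Let $G$ be the group of orientation preserving isometries of $\Hy^{n+1}$, let $K$ be the stabilizer of $o=(0,1)$, and set $\X=\Gamma\backslash G$. We identify $L^2(\M)$ with the $K$-invariant part of $L^2(\X)$. In terms of the action on $\R^n\cup\{\infty\}$, put
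\[
\iota(z)=z/|z|^2,\qquad \nn_x(z)=z+x,\qquad \nb_x=\iota\,\nn_x\,\iota,\qquad \at_t(z)=e^{-t}z .
\]
Then $\nn_x\at_to=(x,e^{-t})$, and $g\mapsto g\at_t$ is the frame flow.

In this section we consider a sequence of triples $(\Gamma,\lambda,u)$ with $\lambda\to\infty$ and $\|u\|=1$. We omit the index, and $o(1)$ refers to this sequence. Write the spectrum of $-\Delta$ as $n^2/4+s^2$. We assume that the spectral measure $\Sigma$ of $u$ satisfies
\begin{equation}\label{window}
{\rm supp}\,\Sigma\subset\{s\in\R:\ |s-\lambda|\le o(1/\log\lambda)\}.
\end{equation}
The spherical principal series acts unitarily on $L^2(\R^n)$ by
\[
\pi_s(g)v=|(g^{-1})'|^{\frac n2+is}\,v\circ g^{-1}.
\]
Its $K$-invariant unit vector is $e^s(z)=c_n(1+|z|^2)^{-n/2-is}$. The function $u$ and the section $s\mapsto e^s$ of $\int^\oplus\pi_s\,d\Sigma$ have the same matrix coefficient, namely the integral of the spherical functions against $\Sigma$. The section is cyclic, because the $\pi_s$ with $s>0$ are irreducible and have distinct Casimir eigenvalues. Hence there is an isometry
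\[
\Phi:L^2(\Sigma;L^2(\R^n))\to L^2(\X)
\]
which intertwines $\int^\oplus\pi_s\,d\Sigma$ with right translation and maps $(e^s)_s$ to $u$.

For $v\in L^2(\R^n)$, let $F_v$ be the image of the constant section $v$, and let $\mu_v=|F_v|^2dg$. Then
\begin{equation}\label{iso}
\|F_v\|=\|v\|,\qquad F_v(g\nn_x)=F_{v(\cdot-x)}(g).
\end{equation}
For a fixed Schwartz function $\phi$, set $\phi_\delta=\delta^{-n/2}\phi(\cdot/\delta)$. Since $\pi_s(\at_{-t})\phi_\delta=e^{-ist}\phi_{\delta e^t}$, condition (\ref{window}) gives
\begin{equation}\label{flow}
\int b(g\at_t)\,d\mu_{\phi_\delta}(g)=\mu_{\phi_{\delta e^t}}(b)+o(1)\|b\|_\infty,\qquad |t|\le C\log\lambda .
\end{equation}

\begin{lemm}\label{proj}
Assume that $\|\phi\|=1$, $\delta\to0$ and $\lambda\delta\to\infty$. If $b$ are uniformly bounded and uniformly Lipschitz functions on $\M$, then $\mu_{\phi_\delta}(b)=\int b|u|^2+o(1)$.
\end{lemm}

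\begin{proof}
The map $v\mapsto v/e^s$ and stereographic projection realize $\pi_s$ on $L^2(\mathbb S^n)$, with $K$ acting by rotations. For $f\in L^2(\mathbb S^n)$, write $\Phi f$ for the image of the constant section $f$ in this model, so that $\Phi1=u$. As $e^\lambda/e^s\to1$ locally uniformly, we have $F_{\phi_\delta}=\Phi f+o(1)$ in $L^2$, where
\[
f=\phi_\delta/e^\lambda,\qquad \|\nabla f\|\le C(\lambda\delta+\delta^{-1})=o(\lambda).
\]
The form $Q(f,f')=\langle b\Phi f,\Phi f'\rangle$ is rotation invariant. By Schur's lemma it is diagonal on spherical harmonics, with an eigenvalue $\beta_k$ in degree $k$, and $\beta_0=\int b|u|^2$. (If $n=1$ there are two eigenvalues in each degree $k\geq1$, treated in the same way.) It suffices to prove that $|\beta_{k+1}-\beta_k|\le C/\lambda$, since then $|Q(f,f)-\beta_0|\le C\|\nabla f\|/\lambda$.

Let $\zeta=\omega_1+i\omega_2$, where $\omega_j$ are the coordinates on $\mathbb S^n$, and let $f_k=\zeta^k/\|\zeta^k\|$. The complexified Lie algebra contains an element $E$ which acts by $E_s=\nabla\zeta\cdot\nabla-(\frac n2+is)\zeta$. We have
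\[
E_\lambda f_k=c_kf_{k+1},\qquad c_k=-\Big(k+\frac n2+i\lambda\Big)\frac{\|\zeta^{k+1}\|}{\|\zeta^k\|},\qquad |c_k|\ge\lambda/C .
\]
The operator $E_s-E_\lambda$ has norm at most $1$ on ${\rm supp}\,\Sigma$, and $Eb$ is bounded. An integration by parts on $\X$ therefore gives
\[
c_k\beta_{k+1}=Q(E_\lambda f_k,f_{k+1})=Q(f_k,E_\lambda^*f_{k+1})+O(1)=c_k\beta_k+O(1). \qedhere
\]
\end{proof}

\subsection{The uncertainty principle}

We write $\hat w=\F w$ for the unitary Fourier transform. The next lemma says that restrictions to unstable and to stable horospheres are Fourier transforms of each other.

\begin{lemm}\label{key}
Let $v=\phi_\delta$ and $w=\psi_{\delta'}$, where $\phi,\psi$ are Schwartz functions, $\delta/\delta'\to\infty$ and $\delta/\delta'=o(\lambda^{1/2})$. Set
\[
f_g(x)=v(x)F_w(g\nn_x),\qquad \tilde f_g(\xi)=\hat w(\xi)F_v(g\nb_{\xi/2\lambda}).
\]
Then $\int_\X\|\F^*f_g-\tilde f_g\|^2dg\to0$.
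\end{lemm}

\begin{proof}
By (\ref{iso}), $\F^*f_g(\xi)=F_{v_\xi}(g)$ with
\[
v_\xi(z)=e^{iz\cdot\xi}(2\pi)^{-n/2}\int v(z-x)w(x)e^{-ix\cdot\xi}dx .
\]
By Plancherel's formula in $\xi$,
\[
\int\|v_\xi-\hat w(\xi)e^{iz\cdot\xi}v\|^2d\xi=\iint|v(z-x)-v(z)|^2|w(x)|^2dx\,dz\le C(\delta'/\delta)^2 .
\]
It remains to show that $\|\pi_s(\nb_{\xi/2\lambda})v-e^{iz\cdot\xi}v\|\to0$, uniformly for $s\in{\rm supp}\,\Sigma$ and $\delta'\xi$ bounded. Rescale $z$ by $\delta$ and put $y=\delta\xi/2\lambda=o(\lambda^{-1/2})$. We must compare
\[
(1-2y\cdot z+|y|^2|z|^2)^{-\frac n2-is}\,\phi(\nb_{-y}z)\qquad\text{and}\qquad e^{2i\lambda y\cdot z}\phi(z).
\]
Their difference tends to zero uniformly for bounded $z$, since $\lambda|y|^2\to0$. Both functions have norm $\|\phi\|$, so the difference tends to zero in $L^2$.
\end{proof}

Set
\[
T=\lfloor\log\lambda\rfloor,\qquad \tau=\lfloor0.45\,T\rfloor .
\]
Fix Schwartz functions $\phi,\psi$ of norm one, with $\phi$ and $\hat\psi$ supported in the unit ball. We define two probability measures on $\X$,
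\[
\Pb^+=\mu_{\psi_{e^{-\tau}}},\qquad \Pb^-=\mu_\phi ,
\]
and write $\E^\pm$ for the expectations.

\begin{prop}[Two-time uncertainty principle]\label{unc}
For Borel sets $E^\pm\subset\X$, let
\[
X_g=\{|x|\le1:g\nn_x\in E^+\},\qquad Y_g=\{|\xi|\le e^\tau:g\nb_{\xi/2\lambda}\in E^-\}.
\]
Then, uniformly in $E^\pm$,
\begin{equation}\label{unc1}
\Pb^+(E^+)+\Pb^-(E^-)\le1+\sup_g\|\one_{Y_g}\F^*\one_{X_g}\|+o(1).
\end{equation}
Moreover, for all bounded measurable sets $X,Y\subset\R^n$,
\begin{equation}\label{unc2}
\|\one_Y\F^*\one_X\|^4\le|Y|\sup_z|X\cap(z-X)| .
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{key} with $\delta=1$ and $\delta'=e^{-\tau}$. By invariance of the Haar measure, $\int\|f_g\|^2dg=1$ and
\[
\Pb^+(E^+)=\int\|\one_{X_g}f_g\|^2dg,\qquad \Pb^-(E^-)=\int\|\one_{Y_g}\tilde f_g\|^2dg .
\]
So (\ref{unc1}) follows from the inequality $\|P+P'\|\le1+\|PP'\|$ for orthogonal projections. If $f$ is supported in $X$, the Cauchy-Schwarz inequality gives
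\[
\|\F^*f\|_{L^4}^4\le\|f*f\|^2\le\sup_z|X\cap(z-X)|\,\|f\|^4 .
\]
H\"older's inequality on $Y$ then gives (\ref{unc2}).
\end{proof}

\section{Cusp excursions}\label{s3}
\setcounter{equation}{0}

This section is purely geometric. We fix a large parameter $H$ and assume that $T$ is large in terms of $H$. Constants depend only on $n$. We write $\eps_H$ for any quantity depending only on $n$ and $H$ that tends to $0$ as $H\to\infty$.

\subsection{Coding}

Let $\eta_B$ be the signed distance to the boundary of a horoball $B$, counted positively inside. If $B$ touches $\R^n$ at $x_B$ and has Euclidean diameter $\varrho$, then
\begin{equation}\label{tent}
\eta_B(x,e^{-t})=\log\frac{\varrho e^{-t}}{|x-x_B|^2+e^{-2t}}\in\min(t-t^-,t^+-t)-[0,\log2],
\end{equation}
where
\[
t^-=-\log\varrho,\qquad t^0=-\log|x-x_B|,\qquad t^+=2t^0-t^- .
\]
If $t^0-t^-\ge H$, we say that the geodesic $(x,e^{-t})$ makes an \emph{excursion} into $B$. Its \emph{ascent} is $[t^-+1,t^0]$, its \emph{top} is $t^0$, its \emph{descent} is $[t^0,t^+-1]$, and its \emph{direction} is the orthant containing $x-x_B$. Ties are broken arbitrarily. When $x_B=x$ or $x_B=\infty$, there is an infinite ascent or descent. During an ascent or a descent the geodesic is inside $B$, so excursions into different horoballs are disjoint.

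For $g\in\X$, we apply this to the family $g^{-1}\mathcal B$ with $x=0$, and write $\eta(t)=\eta(g\at_t)$. Replacing $g$ by $g\nn_x$ amounts to replacing $0$ by $x$. The \emph{word} of $g$ assigns one letter to each interval $[j,j+1]\subset[-T,\tau]$ with $j\in\mathbb Z$. The letter is
\begin{itemize}
\item $\up$ if the interval is contained in an ascent;
\item $\dn$, labelled with the direction, if it is contained in a descent;
\item $0$ otherwise.
\end{itemize}
A \emph{run} is a maximal string of equal letters. There are $O(T/H)$ runs, so the number of possible words is at most $e^{\eps_HT}$.

For an integer interval $J=[a,b]$, let $N_\up(J)$, $N_\dn(J)$ and $N_0(J)$ count the letters of each kind. Along a run of $\up$ or $\dn$, the height changes by plus or minus the length of the run, up to $\log2$. A run of $\dn$ can only be followed by a $0$, so $J$ meets at most $2N_0(J)+2$ nonzero runs. Therefore
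\begin{equation}\label{count}
\begin{aligned}
\big|2N_\up(J)-|J|-(\eta(b)-\eta(a))\big|&\le4N_0(J)+2,\\
\big|2N_\dn(J)-|J|+(\eta(b)-\eta(a))\big|&\le4N_0(J)+2 .
\end{aligned}
\end{equation}
If $\eta(j)>H+3$, the letter of $[j,j+1]$ is nonzero unless this interval contains a top. Between two tops there is an integer time at which $\eta\le1$. Hence
\begin{equation}\label{zeros}
N_0(J)\le2\,\#\{j\in J\cap\mathbb Z:\eta(j)\le H+3\}+1 .
\end{equation}

Consider a run of $\dn$ covering $[t_0,t_1]\subset(-T,\tau)$. Its length $\ell=t_1-t_0$ is at least $H-3$. Put
\[
t_2=t_1-\lceil0.55\,\ell\rceil,\qquad m=\lfloor\ell/(40n)\rfloor,\qquad J=[t_2,t_1+m],\qquad J'=[t_1,t_1+m].
\]
If $J\subset[0,\tau]$, we call $J$ a \emph{block} and $J'$ its \emph{tail}. Since $\eta(t_1)\le2$, estimate (\ref{count}) gives, for $H$ large,
\begin{equation}\label{tail}
N_\up(J')\ge\frac{\ell}{100n}-2N_0(J').
\end{equation}
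The \emph{gain} $\G$ of a word is the maximum of $\sum N_\up(J')$ over all families of blocks with disjoint interiors. Note that $0\le\G\le\tau$.

\subsection{Covering estimates}

Given $C_0\ge1$, we call $[t,t']$ a \emph{climb} for a geodesic if $\eta(t')-\eta(t)\ge t'-t-C_0$. A string of letters $\up$ is a climb with $C_0=1$. Climbs persist, with a larger $C_0$, if the geodesic is moved by a bounded distance.

\begin{lemm}\label{climb}
Consider any family of disjoint horoballs. Let $J_1,\dots,J_r\subset[a,b]$ be intervals with disjoint interiors, and let $I\subset\R^n$ be a ball of radius $e^{-a}$. The set of $x\in I$ for which all the $J_i$ are climbs of $(x,e^{-t})$ can be covered by
\[
C^{r+1}e^{n(b-a-\sum|J_i|)}
\]
balls of radius $e^{-b}$, where $C$ depends only on $n$ and $C_0$.
\end{lemm}

\begin{proof}
Any ball of radius $e^{-t}$ is covered by $Ce^{n(t'-t)}$ balls of radius $e^{-t'}$. By induction, it suffices to show that $C$ balls are enough for the points where $[t,t']$ is a climb. We may assume $t'-t>C_0$. Then $(x,e^{-t'})$ lies in some horoball $B$, and
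\[
\eta_B(x,e^{-t})\ge-C_0,\qquad \eta_B(x,e^{-t'})-\eta_B(x,e^{-t})\ge t'-t-C_0 .
\]
By the first inequality, $B$ meets a fixed hyperbolic ball of bounded radius. As the horoballs are disjoint, this leaves a bounded number of choices for $B$. The second inequality and (\ref{tent}) give $|x-x_B|\le Ce^{-t'}$.
\end{proof}

Fix $g$ and a word $\omega$. Let $X_\omega$ be the set of $|x|\le1$ such that $g\nn_x$ has word $\omega$. The next lemma is the heart of the proof. It says that in $X_\omega\cap(z-X_\omega)$, the ascents in the tail of a block count twice.

\begin{lemm}\label{pair}
Let $J=[t_2,t_1+m]$ be a block of $\omega$ whose tail $J'$ meets $r$ runs of $\up$. For every $z\in\R^n$ and every ball $I$ of radius $e^{-t_2}$, the set $I\cap X_\omega\cap(z-X_\omega)$ can be covered by
\[
C^{r+1}e^{n(|J|-2N_\up(J'))}
\]
balls of radius $e^{-t_1-m}$.
\end{lemm}

\begin{proof}
Let $x$ belong to this set, and put $x'=z-x$. During $[t_0,t_1]$, the geodesics above $x$ and $x'$ descend in horoballs $B$ and $B'$ of $g^{-1}\mathcal B$. Looking at time $t_2$, we see that there are boundedly many choices for $(B,B')$. Fix one, let $W$ be the corresponding set of points $x$, and pick $x_*\in W$. By (\ref{tent}),
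\begin{equation}\label{sizes}
|x-x_B|\approx e^{-t_0},\qquad \varrho\approx e^{t_1-2t_0},
\end{equation}
and the same holds for $x'$ and $B'$. Since $e^{t_0-t_2}\le e^{1-0.45\ell}$ is small, (\ref{sizes}) persists on the ball $I^*=B(x_*,4e^{-t_2})$.

\medskip\noindent\emph{Step 1: periodicity.} The inversion
\[
\mathcal I(x,y)=\varrho\,\frac{(x-x_B,y)}{|x-x_B|^2+y^2}
\]
is an isometry which maps $B$ to $\{y>1\}$. It maps $g^{-1}\mathcal B$ to a family of horoballs that is periodic under a lattice $\Lambda$ of covering radius at most $1$. We also write $\mathcal I(x)$ for the boundary map. It is conformal, with $|D\mathcal I|\approx e^{t_1}$ on $I^*$.

By (\ref{sizes}), for $t\ge t_1$ the point $\mathcal I(x,e^{-t})$ is at bounded distance from $(\mathcal I(x),e^{t_1-t})$. So the strings of $\up$ in $J'$, shifted by $-t_1$, are climbs for the vertical geodesic above $\mathcal I(x)$. Let $Z\subset\R^n$ be the set of all points with this property. It is $\Lambda$-periodic. By Lemma \ref{climb}, its intersection with any unit ball is covered by $\theta e^{nm}$ balls of radius $e^{-m}$, where
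\[
\theta=C^{r+1}e^{-nN_\up(J')}.
\]
Mollify, at scale $e^{-m}$, the indicator function of a $Ce^{-m}$-neighbourhood of $Z$. This gives a $\Lambda$-periodic function $\Psi\ge0$ such that $\Psi(\mathcal I(x))\ge1$ whenever $x$ is within $e^{-t_1-m}$ of $W$. Nonzero vectors of the dual lattice $\Lambda^*$ have length at least $1/2$, so the Fourier coefficients of $\Psi$ satisfy
\begin{equation}\label{coeff}
\hat\Psi(0)\le C\theta,\qquad \sum_{k\in\Lambda^*}|\hat\Psi(k)|\le C\theta e^{nm}.
\end{equation}
Define $\mathcal I'$, $\Lambda'$ and $\Psi'$ in the same way from $B'$.

\medskip\noindent\emph{Step 2: an oscillatory integral.} Let $\chi\ge0$ be a standard cutoff supported in $I^*$ and equal to $1$ on $B(x_*,3e^{-t_2})$. For $(k,k')\in\Lambda^*\times\Lambda'^*$, not both zero, set
\[
\Theta(x)=k\cdot\mathcal I(x)+k'\cdot\mathcal I'(z-x).
\]
We claim that
\begin{equation}\label{osc}
\Big|\int\chi\,e^{2\pi i\Theta}dx\Big|\le Ce^{-nt_2-\ell/20}.
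\end{equation}
Let $\xi=\nabla(k\cdot\mathcal I)(x_*)$ and $\mathbf b=(x_*-x_B)/|x_*-x_B|^2$. A direct computation shows that the Hessian of $k\cdot\mathcal I$ at $x_*$ is
\[
A(\xi,\mathbf b)=-2\big(\xi\otimes\mathbf b+\mathbf b\otimes\xi-(\xi\cdot\mathbf b){\rm Id}\big).
\]
This is bilinear in $(\xi,\mathbf b)$. Since $A(\xi,\mathbf b)\mathbf b=-2|\mathbf b|^2\xi$, its norm is at least $2|\xi||\mathbf b|$. Define $\xi'$ and $\mathbf b'$ similarly at $z-x_*$. Then, at $x_*$,
\[
\nabla\Theta=\xi-\xi',\qquad \nabla^2\Theta=A(\xi,\mathbf b+\mathbf b')+A(\xi'-\xi,\mathbf b').
\]
The two descents have the same direction, so $\mathbf b\cdot\mathbf b'\ge0$. Hence $|\mathbf b+\mathbf b'|\approx|\mathbf b'|\approx e^{t_0}$. With $L=|k|+|k'|\ge1/2$, we also have $|\xi|+|\xi'|\approx Le^{t_1}$. It follows that for some unit vector $e$, at $x_*$,
\[
|\partial_e\Theta|\ge cLe^{t_1}\qquad\text{or}\qquad|\partial_e^2\Theta|\ge cLe^{t_0+t_1}.
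\]
The derivatives of $\Theta$ of order $j$ are $O(Le^{t_1+(j-1)t_0})$ on $I^*$. So the lower bound holds throughout $I^*$, with $c/2$ in place of $c$, when $H$ is large.

Now integrate along lines parallel to $e$ and compare with the trivial bound $Ce^{-nt_2}$. In the first case, an integration by parts gains a factor $e^{t_2-t_1}$. In the second, van der Corput's lemma \cite[Ch.~VIII]{Ste} gains $e^{t_2-(t_0+t_1)/2}$. Both factors are at most $e^{-\ell/20}$, which proves (\ref{osc}).

\medskip\noindent\emph{Step 3: conclusion.} Expand $\Psi$ and $\Psi'$ in Fourier series. By (\ref{coeff}), (\ref{osc}) and $2nm\le\ell/20$,
\[
\int\chi(x)\Psi(\mathcal I(x))\Psi'(\mathcal I'(z-x))\,dx\le C\theta^2e^{-nt_2}\big(1+e^{2nm-\ell/20}\big)\le C\theta^2e^{-nt_2}.
\]
The integrand is at least $1$ on the $e^{-t_1-m}$-neighbourhood of $W$. So $W$ is covered by $C\theta^2e^{n|J|}$ balls of that radius.
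\end{proof}

Define the functions of the word
\[
U=N_\up([0,\tau]),\qquad D=N_\dn([-T,\tau-T]).
\]
Let $Y_\omega$ be the set of $|\xi|\le e^\tau$ such that $g\nb_{\xi/2\lambda}$ has word $\omega$.

\begin{prop}\label{sets}
For all $g$, $\omega$ and $z$,
\[
|X_\omega\cap(z-X_\omega)|\le e^{-n(U+\G)+\eps_HT},\qquad |Y_\omega|\le e^{n(\tau-D)+\eps_HT}.
\]
\end{prop}

\begin{proof}
Choose blocks realizing $\G$. Start from the unit ball at time $0$. Apply Lemma \ref{pair} on each block and Lemma \ref{climb} on the intervals between blocks. All the letters $\up$ of a block lie in its tail. We thus obtain a cover by $C^{T/H}e^{n(\tau-U-\G)}$ balls of radius $e^{-\tau}$, which gives the first bound.

For the second, note that $\nb_y\at_{-t}o=\iota(y,e^{-t})$. Hence the descents of $g\nb_y$ in $[-T,\tau-T]$ give climbs in $[T-\tau,T]$ for the family $\iota g^{-1}\mathcal B$. Apply Lemma \ref{climb} to the ball $|y|\le e^{\tau-T}$, and rescale by $2\lambda\approx e^T$.
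\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

\subsection{Reduction of the problem}\label{red}

We first show that nonzero modes do not go above the height $\log\lambda$. Let $Y\ge4$. Let $\chi$ be a function of $\eta$, with bounded derivative, which vanishes for $y\le Y/2$ and equals $1$ for $y\ge Y$. Since nonzero vectors of $\Lambda^*$ have length at least $1/2$,
\[
\frac{\pi^2Y^2}4\|\chi\Pi^cu\|^2\le\|\nabla(\chi\Pi^cu)\|^2={\rm Re}\,\langle-\Delta u,\chi^2\Pi^cu\rangle+\big\||\nabla\chi|\,\Pi^cu\big\|^2 .
\]
Therefore
\begin{equation}\label{agmon}
\Big(\frac{\pi^2Y^2}4-\lambda^2\Big)\|\chi\Pi^cu\|^2\le\|(\Delta+\lambda^2)u\|\,\|u\|+C\|u\|^2 .
\end{equation}

Suppose that Theorem \ref{main} fails. Then there is a sequence $(\Gamma,\mathcal B,\lambda,u)$ with $\lambda\to\infty$, $\|u\|=1$ and $\|(\Delta+\lambda^2)u\|=o(\lambda/\log\lambda)$, such that
\begin{equation}\label{bad}
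\|u\|_{L^2(\eta\le R)}\to0\ \text{ for every }R,\qquad \|u\|_{L^2(\eta\ge\log\lambda)}\to0 .
\end{equation}
For the last limit we used (\ref{agmon}) with $Y=\lambda$. A spectral projection changes $u$ by $o(1)$ and, after normalization, ensures (\ref{window}). Passing to a subsequence, we may assume that the law of $\eta/T$ under $|u|^2$ converges to a probability measure $\nu$ on $[0,1]$. Put
\[
\kappa=\max{\rm supp}\,\nu .
\]

We attach the time range $[\tau-T,\tau]$ to $\Pb^+$, and the range $[-T,0]$ to $\Pb^-$. Lemma \ref{proj} and (\ref{flow}) apply uniformly to the times at distance at least $\eps T$ from the ends of these ranges. The function $\eta(t)$ is $1$-Lipschitz. Together with (\ref{bad}) and (\ref{zeros}), this gives the following facts for each of the two measures on its range, for any fixed $H$ and $\eps>0$.
\begin{enumerate}
\item[(a)] The law of $\eta(t)/T$ converges to $\nu$, uniformly in $t$.
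\item[(b)] With probability $1-o(1)$, we have $\eta(t)\le(\kappa+\eps)T$ on the whole range.
\item[(c)] The expected number of letters $0$ in the range is $o(T)$.
\end{enumerate}
For (b), apply (a) at $O(1/\eps)$ equally spaced times. By (a), an increment of $\eta$ within the range has expectation $o(T)$. So (\ref{count}) and (c) give
\begin{equation}\label{half}
\E^+U=\tau/2+o(T),\qquad \E^-D=\tau/2+o(T).
\end{equation}

Suppose that $\kappa>0$ and $\eps\ll\kappa$, and let $t_*$ be a time at distance more than $3\eps T$ from the ends of the range. By (a) and (b), with probability bounded below independently of $H$, we have $\eta(t_*)\ge(\kappa-\eps)T$ while $\eta\le(\kappa+\eps)T$ on the range. By (\ref{tent}), there is then an excursion with
\begin{equation}\label{top}
t^0=t_*+O(\eps T),\qquad t^+-t^0=\kappa T+O(\eps T).
\end{equation}

\subsection{The case $\kappa>3/4$}

Here volume bounds suffice. Use (\ref{top}) for $\Pb^-$, with $t_*=-0.99\,T$ and $\eps$ small. The descent starts before $-0.98\,T$, and $t^+\in[-0.245\,T,\,0.015\,T]$. Since $\eta(t^+)\le1$, the event
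\[
E^-=\{D\ge\tau-0.02\,T,\ \ \eta(0)\le0.25\,T\}
\]
satisfies $\liminf\Pb^-(E^-)>0$. By (c), the event $E^+=\{N_0([0,\tau])\le\eps T\}$ has $\Pb^+(E^+)\to1$.

If $Y_g$ is nonempty, then $\eta(g\nn_x)\le0.25\,T+O(1)$ for all $|x|\le1$. By (\ref{count}), every word occurring in $X_g$ then has $U\ge0.09\,T$. We sum over words, using (\ref{unc2}) and Proposition \ref{sets}, and obtain
\[
\|\one_{Y_g}\F^*\one_{X_g}\|\le e^{\eps_HT}\,e^{n(0.02-0.09)T/4}.
\]
For $H$ large this tends to zero, which contradicts (\ref{unc1}).

\subsection{The case $\kappa\le3/4$}

We first prove that the gain is small on average. Fix $\gamma\in(0,1)$. For $s\in[0,2]$, take
\[
E^+=\{U+\G\ge s\tau\},\qquad E^-=\{D\ge(1-s+\gamma)\tau\}.
\]
Summing over words as before gives $\|\one_{Y_g}\F^*\one_{X_g}\|\le e^{\eps_HT-n\gamma\tau/4}$. This tends to zero if $H$ is large in terms of $\gamma$. Thus (\ref{unc1}) yields, uniformly in $s$,
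\[
\Pb^+\big(U+\G\ge s\tau\big)\le\Pb^-\big((1+\gamma)\tau-D>s\tau\big)+o(1).
\]
Integrating in $s$, we get $\E^+(U+\G)\le(1+\gamma)\tau-\E^-D+o(T)$. By (\ref{half}),
\begin{equation}\label{smallgain}
\E^+\G\le\gamma\tau+o(T).
\end{equation}
We shall reach a contradiction by showing that $\liminf\E^+\G/T\ge c_0$, for some $c_0>0$ independent of $H$.

Assume first that $\kappa>0$. Use (\ref{top}) for $\Pb^+$, with $t_*=(0.01-0.45\,\kappa)T$. The descent gives a run of length $\ell=\kappa T+O(\eps T)$. The associated interval $J$ is contained in
\[
[\,0.01\,T,\ (0.01+0.575\,\kappa)T\,]+O(\eps T).
\]
Since $0.01+0.575\cdot\frac34<0.45$, this is a block when $\eps$ is small. Then (\ref{tail}) and (c) give the required lower bound.

Assume finally that $\kappa=0$. With probability $1-o(1)$, we have $\eta\le\eps T$ on the range of $\Pb^+$ and $N_0([0,\tau])\le\eps T$. By (\ref{count}), $N_\dn([0,\tau])\ge\tau/2-C\eps T$. The runs of $\dn$ meeting $[0,\tau]$ have length at most $\eps T+1$. So all of them give blocks, except those within $C\eps T$ of the ends of $[0,\tau]$. For small $\eps$, the runs which give blocks have total length at least $\tau/3$.

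Apply Vitali's covering lemma to the corresponding intervals $[t_0,t_1+m]$. We get a disjoint subfamily of total length at least $\tau/9$, hence with $\sum\ell\ge\tau/18$. By (\ref{tail}),
\[
\G\ge\frac{\tau}{1800\,n}-2\eps T .
\]
In both cases (\ref{smallgain}) is violated for small $\gamma$. This proves Theorem \ref{main}. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor}.} Let $-\Delta u=\lambda^2u$ and $\Pi u=0$. If $\lambda\ge\lambda_0$, apply Theorem \ref{main}. If $\lambda<\lambda_0$, apply (\ref{agmon}) with $Y$ large in terms of $\lambda_0$. It shows that at most half of the mass lies in $\{\eta\ge\log Y\}$. \qed

\section{Strichartz estimates}\label{s5}

In this section $n=1$ and $\mathcal S$ is the fixed surface of Theorem \ref{str}. It consists of a compact part and finitely many ends. Each end carries a coordinate $r>0$. The metric is $dr^2+e^{-2r}d\theta^2$ in a cusp, where $r=\eta$, and $dr^2+\cosh^2r\,d\theta^2$ in a funnel. There is at least one funnel, so the limit set $\mathcal L$ of $\Gamma$ is nowhere dense.

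\subsection{Observability from the funnels}

We shall use Beurling's gap theorem \cite[Ch.~VII]{Koo}. It states that a finite measure on $\R$ is zero under the following two conditions:
\begin{itemize}
\item its Fourier transform vanishes on an interval;
\item it vanishes on disjoint intervals $(a_k,b_k)\subset(0,\infty)$ with $a_k\to\infty$ and $\sum(b_k-a_k)^2/a_k^2=\infty$.
\end{itemize}
When the gaps satisfy $b_k-a_k\ge ca_k$, the theorem also applies to tempered distributions. Indeed, one can convolve with a bump function, and multiply by a Schwartz function with spectrum close to $0$.

\begin{prop}\label{funnel}
Let $\Omega$ be the region $\{r>R\}$ in the funnels, for some $R>0$. For $\lambda$ large and $u\in{\rm Dom}(\Delta)$,
\[
\|u\|\le C\Big(\|u\|_{L^2(\Omega)}+\|\Pi u\|_{L^2(\eta\ge\log\lambda)}+\frac{\log\lambda}\lambda\|(\Delta+\lambda^2)u\|\Big).
\]
\end{prop}

\begin{proof}
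Otherwise there is a normalized sequence for which the three terms tend to zero. By Theorem \ref{main}, a fixed proportion of its mass stays in a compact set. As in Subsection \ref{red}, we may assume (\ref{window}).

\medskip\noindent\emph{Step 1: the limit measure.} Compactify $\X$ as $\overline\X=\X\sqcup\partial\Hy^2\sqcup\{*\}$. A sequence tends to $*$ if it goes to infinity in the funnels. It tends to $\zeta\in\partial\Hy^2$ if $\eta(g)\to\infty$ and the horoball of $g^{-1}\mathcal B$ containing $o$ has its centre tending to $\zeta$. The right action of $G$ extends continuously, with $\zeta\cdot g=g^{-1}(\zeta)$ and $*$ fixed.

Let $\phi,\psi$ have norm one. For $b\in C(\overline\X)$, Lemma \ref{key} and Plancherel's formula give
\begin{equation}\label{planch}
\iint b(g\nn_{-x})|v(x)|^2dx\,d\mu_w=\iint b(g\nb_{-\xi/2\lambda})|\hat w(\xi)|^2d\xi\,d\mu_v+o(1).
\end{equation}
Take $\delta'=\lambda^{-3/4}$. We find that, along a subsequence, all the measures $\mu_{\phi_\delta}$ with $\lambda^{-2/3}\le\delta\le\lambda^{-1/3}$ converge to the same probability measure $\mu$ on $\overline\X$. By (\ref{flow}), $\mu$ is invariant under $\at_t$. By Lemma \ref{proj}, $\mu(\X)>0$, and $\mu$ gives no mass to $*$ or to the points above $\Omega$. A geodesic with an endpoint outside $\mathcal L$ enters $\Omega$. Hence $\mu$ is carried by
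\[
Z=\{g\in\X:\ g(0),g(\infty)\in\mathcal L\}\cup\{0,\infty\}.
\]

\noindent\emph{Step 2: a random distribution.} Put $\delta_0=(2\lambda)^{-1/2}$ and $g_\pm=g\at_{\pm\frac12\log2\lambda}$. Let $h_k$, $k\ge0$, be the Hermite functions, and set
\[
F_k=F_{(h_k)_{\delta_0}},\qquad \mathcal W^2=\sum_k(1+k)^{-2}|F_k|^2 .
\]
Push the measure $\mathcal W^2dg$ forward by the map $g\mapsto(g_+,g_-,(F_k/\mathcal W)_k)$. This map takes values in the compact space $\overline\X^2\times\{(f_k):|f_k|\le1+k\}$. Let $\mathbf P$ be a subsequential limit of these finite measures. We regard $(f_k)$ as the tempered distribution $f$ with $f(h_k)=f_k$.

Use (\ref{flow}), and then (\ref{planch}) with $(\delta,\delta')=(1,\lambda^{-1/3})$ and with $(\delta,\delta')=(\lambda^{-2/3},1/2\lambda)$. For every Schwartz function $\phi$ we obtain
\begin{align}
\int b(g_+)|f(\phi)|^2d\mathbf P&=\iint b(g\nn_{-x})|\phi(x)|^2dx\,d\mu(g),\label{plus}\\
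\int b(g_-)|f(\phi)|^2d\mathbf P&=\iint b(g\nb_{-\xi})|\hat\phi(\xi)|^2d\xi\,d\mu(g).\label{minus}
\end{align}
These identities extend to bounded Borel functions $b$.

In (\ref{plus}), take $\phi\in C_0^\infty$, and let $b$ be the indicator function of the set of $g$ such that $g\nn_x\notin Z$ for all $x\in{\rm supp}\,\phi$. The right side vanishes. Let $\phi$ range over a countable dense family, and argue in the same way with (\ref{minus}). We conclude that $\mathbf P$-almost everywhere:
\begin{itemize}
\item $f$ vanishes on every open interval on which $g_+\nn_x\notin Z$;
\item $\F^*f$ vanishes on every open interval on which $g_-\nb_\xi\notin Z$.
\end{itemize}

\noindent\emph{Step 3: gaps.} Fix $\phi$ of norm one. We work with the probability measure $\mathbf P_\phi=|f(\phi)|^2\mathbf P$, for which $f\ne0$ and $g_\pm\neq*$ almost surely.

If $g_+\ne\infty$, then $f$ vanishes on an interval. Indeed, $\{x:g_+\nn_x\in Z\}$ is nowhere dense when $g_+\in\X$, and is a single point when $g_+\in\partial\Hy^2\setminus\{\infty\}$.

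If $g_-\ne0$, we claim that $\F^*f$ has gaps as in Beurling's theorem. For $g_-\in\partial\Hy^2\setminus\{0\}$, its support is at most one point. Now let $g_-\in\X$. The set of points whose forward orbit returns to some compact set at arbitrarily large times is invariant under $\nb_\xi$. By Poincar\'e recurrence and (\ref{minus}), $g_-$ almost surely belongs to it. So $g_-\at_{t_k}$ stays in a compact set for some $t_k\to+\infty$.

For $g$ in a compact set, the closed nowhere dense set $\{\xi:g\nb_\xi(\infty)\in\mathcal L\}$ omits a subinterval of $[1,2]$ of length at least $c>0$. Since $g_-\nb_\xi\at_t=g_-\at_t\nb_{e^{-t}\xi}$, the distribution $\F^*f$ has a gap of length $ce^{t_k}$ in $[e^{t_k},2e^{t_k}]$ for every $k$. This proves the claim.

By Beurling's theorem, $\mathbf P_\phi$-almost surely $g_+=\infty$ or $g_-=0$. By (\ref{plus}) and (\ref{minus}), these two events have probabilities $\mu(\{\infty\})$ and $\mu(\{0\})$. Thus $\mu(\{0,\infty\})=1$, which contradicts $\mu(\X)>0$.
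\end{proof}

\subsection{Resolvent estimates}

We call \emph{channels} the Fourier modes of the funnels and the zero modes of the cusps. After conjugation by the square root of the volume density, $-\Delta-\frac14$ acts on a channel as $-\partial_r^2+V$. Here $V=0$ in a cusp, and $V$ is a positive multiple of $\cosh^{-2}r$ in a funnel. In all cases
\[
-V'\ge V\ge0\qquad\text{for }r\ge1 .
\]
For $R\ge1$, let $P_R$ be the orthogonal projection which removes the part $r>R$ of every channel. It keeps the nonzero modes in the whole of each cusp.

\begin{prop}\label{res}
For $\lambda$ large and $0<\eps\le1$,
\[
\big\|P_R\big(-\Delta-\tfrac14-\lambda^2-i\eps\big)^{-1}P_R\big\|\le C\frac{\log\lambda}\lambda .
\]
\end{prop}

\begin{proof}
Let $(-\Delta-\frac14-\lambda^2-i\eps)u=f$ with $f=P_Rf$, and set $N=\|f\|\,\|P_Ru\|$. Pairing the equation with $u$ gives
\[
\eps\|u\|^2\le N,\qquad \|\nabla u\|^2\le2\lambda^2\|u\|^2+N .
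\]
Let $v$ be the component of $u$ in a channel, and put $j_v=2\eps\int_R^\infty|vv'|$. Summing over the channels, $\sum j_v\le C\lambda N$. For $r\ge R$, consider
\[
e=|v'|^2+(\lambda^2-V)|v|^2=2|v'|^2-\tfrac12(|v|^2)'' .
\]
Differentiating the first expression and integrating from infinity, we get
\begin{equation}\label{energy}
e(r)+\int_r^\infty|V'||v|^2\le j_v .
\end{equation}
Average (\ref{energy}) against a bump function on $[R,R+1]$, using the second expression for $e$. This gives
\[
\int_{R+1}^\infty V|v|^2\le j_v+C\int_R^{R+1}|v|^2 .
\]
Now put $L=\log\lambda$ and integrate the inequality $e\le j_v$ over $[R+1,R+1+L]$. We obtain
\begin{equation}\label{chan}
\sum_{\rm channels}\int_{R+1}^{R+1+L}\big(|v'|^2+\lambda^2|v|^2\big)\le C\big(L\lambda N+\|P_{R+1}u\|^2\big).
\end{equation}
Let $\tilde u$ be obtained from $u$ by multiplying each channel by $\chi((r-R-1)/L)$, where $\chi$ is smooth, equals $1$ on $(-\infty,0]$ and vanishes on $[1,\infty)$. Apply Proposition \ref{funnel} to $\tilde u$, with $\Omega=\{r>R+1\}$. The two observation terms are controlled by (\ref{chan}). So is the commutator with the cutoff, which carries a factor $1/L$. Since $\|P_{R+1}u\|\le\|\tilde u\|$, we get
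\[
\|\tilde u\|\le C\frac L\lambda\|f\|+C\Big(\frac L\lambda\|f\|\,\|\tilde u\|\Big)^{1/2}+C\frac L\lambda\|\tilde u\| .
\]
Hence $\|P_Ru\|\le\|\tilde u\|\le CL\lambda^{-1}\|f\|$.
\end{proof}

By Kato's theorem \cite[Theorems XIII.25 and XIII.30]{RS}, a uniform bound on the cutoff resolvent above a spectral interval gives the corresponding smoothing estimate. Thus, for $\varphi\in C_0^\infty(0,\infty)$ and small $h$,
\begin{equation}\label{smooth}
\int_\R\|P_Re^{it\Delta}\varphi(-h^2\Delta)u_0\|^2dt\le Ch|\log h|\,\|u_0\|^2 .
\end{equation}

\subsection{Proof of Theorem \ref{str}}

We combine (\ref{smooth}) with semiclassical estimates, following the scheme of \cite{BGH}. Let $u$ solve the Schr\"odinger equation on $\mathcal S$. We use two models, whose Laplacians we denote by $\hat\Delta$.
\begin{itemize}
\item For $\chi\in C_0^\infty(\mathcal S)$, we regard $w=\chi u$ as a function on a closed surface. There (\ref{semi}) holds with $\sigma=0$, by \cite{BGT}.
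\item For $\chi(r)$ equal to $0$ near $r=0$ and to $1$ for $r\ge1/2$, we regard $w=\chi\Pi^cu$ as a function on the cusps, with the Dirichlet condition at $r=0$. By \cite[Theorem 1.3]{Bou}, the nonzero modes satisfy (\ref{semi}) with $\sigma=\sigma_{\rm S}$, the $L^q$ norm being taken over $r\ge1$.
\end{itemize}
In both cases, decompose the frequencies above $1/h$ dyadically. For any interval $I$ of length $h$, this gives
\[
\|e^{it\hat\Delta}w_0\|_{L^p(I;L^q)}\le Ch^{-\sigma}\|(1-h^2\hat\Delta)w_0\| .
\]
The function $w$ solves the model equation with a source term $[\Delta,\chi]u$ or $[\Delta,\chi]\Pi^cu$. This term is of first order and compactly supported. Apply Duhamel's formula from a time $t'\in I$, average over $t'$, and use interior elliptic regularity. For $R$ large enough, we find
\begin{equation}\label{local}
\|w\|_{L^p(I;L^q)}\le Ch^{-\sigma-\frac12}\sum_{k=0}^2\|P_R(h^2\Delta)^ku\|_{L^2(I;L^2)} .
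\end{equation}
Take $u=e^{it\Delta}\varphi(-h^2\Delta)u_0$ with $\varphi\in C_0^\infty(0,\infty)$. Each $(h^2\Delta)^ku$ is of the same form, so it satisfies (\ref{smooth}). Since $p\ge2$, summing (\ref{local}) over a partition of $\R$ into intervals of length $h$ gives
\[
\|w\|_{L^p(\R;L^q)}\le Ch^{-\sigma}|\log h|^{1/2}\|u_0\| .
\]
Bounded frequencies are handled on $[0,1]$ by (\ref{local}) with $h=1$. Summing over dyadic $h$ with the triangle inequality costs $\eps$ derivatives. The part $0<r\le1$ of the cusps is covered by the first model. This proves both estimates.

For optimality, we use the wave packets constructed in the proof of \cite[Theorem 1.5]{Bou}. They lie in the first nonzero mode of a hyperbolic cusp, and are supported where $r=|\log h|+O(1)$. They have $H^\sigma$ norm $O(h^{-\sigma})$ and $L^p([0,h];L^q)$ norm at least $ch^{-\sigma_{\rm S}}$. They solve the equation on $[0,h]$ up to errors of arbitrarily high order in $h$, in any fixed Sobolev norm. Being supported in the cusp, they are approximate solutions on $\mathcal S$ as well. Hence no $\sigma<\sigma_{\rm S}$ is possible. \qed

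\begin{thebibliography}{99}

\bibitem{AN} {\sc N. Anantharaman, S. Nonnenmacher}, {\it Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier 57 (2007)

\bibitem{Bou} {\sc J.-M. Bouclet}, {\it Strichartz inequalities on surfaces with cusps}, arXiv (2014)

\bibitem{BD} {\sc J. Bourgain, S. Dyatlov}, {\it Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018)

\bibitem{BGT} {\sc N. Burq, P. G\'erard, N. Tzvetkov}, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004)

\bibitem{BGH} {\sc N. Burq, C. Guillarmou, A. Hassell}, {\it Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, GAFA 20 (2010)

\bibitem{CD} {\sc A. Cohen, S. Dyatlov}, {\it Nonlinear uncertainty principle}, arXiv:2610.37549

\bibitem{CLT} {\sc A. Cohen, Z. Li, Z. Tao}, {\it Escape of mass for finite-area hyperbolic surfaces}, arXiv:2610.37573

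\bibitem{DJ} {\sc S. Dyatlov, L. Jin}, {\it Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. 220 (2018)

\bibitem{DZ} {\sc S. Dyatlov, J. Zahl}, {\it Spectral gaps, additive energy, and a fractal uncertainty principle}, GAFA 26 (2016)

\bibitem{EKP} {\sc M. Einsiedler, S. Kadyrov, A. Pohl}, {\it Escape of mass and entropy for diagonal flows in real rank one situations}, Israel J. Math. 210 (2015)

\bibitem{ELMV} {\sc M. Einsiedler, E. Lindenstrauss, Ph. Michel, A. Venkatesh}, {\it The distribution of closed geodesics on the modular surface, and Duke's theorem}, Enseign. Math. 58 (2012)

\bibitem{FN} {\sc F. Faure, S. Nonnenmacher}, {\it On the maximal scarring for quantum cat map eigenstates}, Comm. Math. Phys. 245 (2004)

\bibitem{dFS} {\sc A. de Faveri, Z. Shem-Tov}, {\it Non-escape of mass for arithmetic quantum limits on hyperbolic 4-manifolds}, arXiv (2024)

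\bibitem{HSTZ} {\sc X. Huang, C. D. Sogge, Z. Tao, Z. Zhang}, {\it Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238

\bibitem{Koo} {\sc P. Koosis}, {\it The logarithmic integral I}, Cambridge Univ. Press (1988)

\bibitem{Lin} {\sc E. Lindenstrauss}, {\it Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. 163 (2006)

\bibitem{RS} {\sc M. Reed, B. Simon}, {\it Methods of modern mathematical physics IV}, Academic Press (1978)

\bibitem{SV} {\sc L. Silberman, A. Venkatesh}, {\it On quantum unique ergodicity for locally symmetric spaces}, GAFA 17 (2007)

\bibitem{Sou} {\sc K. Soundararajan}, {\it Quantum unique ergodicity for $SL_2(\mathbb Z)\backslash\mathbb H$}, Ann. of Math. 172 (2010)

\bibitem{Ste} {\sc E. Stein}, {\it Harmonic analysis}, Princeton Univ. Press (1993)

\bibitem{Wan} {\sc J. Wang}, {\it Strichartz estimates for convex co-compact hyperbolic surfaces}, Proc. AMS 147 (2019)

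\bibitem{Wol} {\sc S. Wolpert}, {\it Semiclassical limits for the hyperbolic plane}, Duke Math. J. 108 (2001)

\bibitem{Zel} {\sc S. Zelditch}, {\it Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. 55 (1987)

\end{thebibliography}
\end{document}
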